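\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.4in]{geometry}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
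\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Level}{Level}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Power operations on equivariant TMF]{Power operations on equivariant topological modular forms from isogenies of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Isogenies of formal groups govern the power operations on Morava $E$-theory, and isogenies of elliptic curves have long been expected to provide power operations on equivariant elliptic cohomology. We prove this in its fully coherent form. The globally equivariant spectrum of topological modular forms admits an essentially unique system of multiplicative norms, and so it is ultra-commutative for the family of finite groups. On geometric fixed points, the norms are the maps that divide an elliptic curve by the image of a level structure.
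\end{abstract}

\maketitle

\section{Introduction}

The power operations on Morava $E$-theory reflect the isogenies of its formal group $\G$. By a theorem of Strickland \cite{Str}, a quotient of $E^0(B\Sigma_m)$ classifies the subgroups of $\G$ of order $m$. Ando, Hopkins, and Strickland \cite{AHS} showed that the additive power operation classifies the quotient of $\G$ by the universal subgroup. The operations themselves exist for a formal reason: the Borel equivariant theory attached to an $E_\infty$-ring always has multiplicative norms.

This reason is lost when $\G$ is replaced by a $p$-divisible group with an \'etale part, because the corresponding equivariant theory is no longer Borel. The would-be targets of power operations are understood in the split case. Schlank and Stapleton \cite{SS} and Huan and Stapleton \cite{HS} describe the cohomology of the iterated free loop spaces $\cL^hB\Sigma_m$ and $\cL^hBA$, modulo transfers, by means of subgroups and level structures in $\G\oplus(\Q_p/\Z_p)^h$. As is explained in \cite{HS}, one does not expect power operations on these loop space theories. One expects them on richer theories that map to them.

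The principal example is Lurie's equivariant elliptic cohomology \cite{Survey,Ell3}. The idea that isogenies of elliptic curves should act on it by power operations goes back to Ando \cite{Ando} and is a theme of Rezk's address \cite{ICM}. Operations have been constructed for the Tate curve by Ando, Ganter, and Huan \cite{Ando,Gan13,Huan}, and over the complex numbers by Ganter \cite{Gan09} and by Barthel, Berwick-Evans, and Stapleton \cite{BBS}. Gepner and Meier \cite{GM} and Gepner, Linskens, and Pol \cite{GLP} have represented the integral theory by $E_\infty$-rings in genuine equivariant spectra, but such rings need not have norms. In this paper we construct the norms for the universal elliptic curve, integrally and with all coherences, and we prove that they are unique.

We introduce some notation in order to state the results. Let $\cM$ be the spectral moduli stack of oriented elliptic curves, with universal curve $\cC$ and ring of functions $\cO(\cM)=\TMF$. Equivariant elliptic cohomology is a global ring $R$. It assigns to each compact Lie group $\Gamma$ an $E_\infty$-ring $R_\Gamma$ in genuine $\Gamma$-spectra. For an abelian group $A$ with Pontryagin dual $A^*$, the fixed points are
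\[
R^A=\cO(\Hom(A^*,\cC)).
\]
A \emph{normed structure} on $R$ is a coherent system of ring maps
\[
N_{\Gamma'}^{\Gamma}R_{\Gamma'}\longrightarrow R_\Gamma,
\]
one for each subgroup $\Gamma'\subseteq\Gamma$ of finite index, that is compatible with composition and with restriction along all homomorphisms. The precise definition is in Section \ref{recol}.

\begin{thm}\label{main}
The space of normed structures on $R$ is contractible.
\end{thm}

Lenz, Linskens, and P\"utzst\"uck \cite{LLP} have shown that, for finite groups, normed structures are modelled by strictly commutative multiplications. Thus Theorem \ref{main} has the following consequence.

\begin{cor}
For each finite group $G$, the genuine $G$-spectrum $\TMF_G=R_G$ is a commutative $G$-ring spectrum with all Hill--Hopkins--Ravenel norms. These assemble to an ultra-commutative ring spectrum in the sense of Schwede \cite{Sch} for the family of finite groups.
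\end{cor}

The norms have the predicted form. For a finite abelian group $G$, let $\Inj(G^*,\cC)\subseteq\Hom(G^*,\cC)$ be the open substack of fiberwise injective homomorphisms. Its ring of functions is the geometric fixed point spectrum $\Phi^GR$.

\begin{thm}\label{hecke}
Let $H$ be a subgroup of a finite abelian group $G$. The map $\Phi^HR\to\Phi^GR$ given by the norm is induced by a map of spectral stacks $\Inj(G^*,\cC)\to\Inj(H^*,\cC)$. On the underlying classical stacks this map is
\[
(C,\ l\colon G^*\to C)\longmapsto\bigl(C/l((G/H)^*),\ \bar l\colon H^*\to C/l((G/H)^*)\bigr).
\]
\end{thm}

The formula in Theorem \ref{hecke} is easy to guess. The difficulty is to glue these maps coherently, for all groups at once, to the Frobenius maps that every $E_\infty$-ring carries. We avoid comparing the two directly. Instead, we ask that a norm map be natural for all abelian compact Lie groups over $G$. The tori among these remember the elliptic curve itself, and not only its torsion. On each stratum of the isotropy separation of $R_G$, and on each overlap of strata, a natural norm map turns out to be the same thing as a point of $\cM$ together with an identification of the corresponding curve with a specified quotient curve. Such data form a contractible space. A limit of contractible spaces is contractible, so there is nothing left to glue. A formal argument with monads then supplies the higher coherences.

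We recall that Balderrama, Davies, and Linskens have announced in lectures a program to construct norms on theories of this kind, starting from the isogeny description of the geometric norms. We do not know of a written account of that construction and do not use it. Quotients of oriented elliptic curves are studied by Grossman-Naples \cite{GN}. The idea of recovering a curve from its equivariant cohomology theory, which we use in Section \ref{universal}, is in the spirit of \cite{GM} and may overlap with \cite{LMN}. We prove what we need about these matters. We make no claim about connective versions of $\TMF$ or about theories of height greater than two.

\section{Recollections on norms}\label{recol}

We recall the formalism of norms and note that it extends from finite groups to compact Lie groups. All categories are $\infty$-categories, and rings in them are $E_\infty$-rings. A \emph{tensor category} is a presentably symmetric monoidal stable category. A \emph{tensor functor} is symmetric monoidal and preserves colimits.

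Let $\cG$ be the category of finite disjoint unions of objects $B\Gamma$, where $\Gamma$ is a compact Lie group and $\Map(B\Gamma',B\Gamma)=\Hom(\Gamma',\Gamma)_{h\Gamma}$. Let $\cT\subset\cA\subset\cG$ be the full subcategories on the objects $B\Gamma$ with $\Gamma$ a torus and with $\Gamma$ abelian, respectively. In $\cA$ we have
\begin{equation}\label{maps}
\Map(BA,BA')\simeq\Hom(A,A')\times BA'.
\end{equation}
A map in $\cG$ is \emph{injective} if, on each component, it is induced by the inclusion of a closed subgroup. It is a \emph{cover} if these subgroups have finite index. Covers of $B\Gamma$ correspond to finite $\Gamma$-sets and can be pulled back along any map. Let $\Span$ be the category of spans $X\leftarrow Z\to Y$ in $\cG$ whose forward map is a cover. It contains $\cG^{\op}$.

\begin{prop}
There is a product-preserving functor $X\mapsto\Sp^X$ from $\Span$ to symmetric monoidal categories whose value on $B\Gamma$ is the category of genuine $\Gamma$-spectra. Backward maps act by restriction. Forward maps act by the norms of \cite{HHR}, which preserve sifted colimits.
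\end{prop}

\begin{proof}
For finite groups this is \cite[Section 9]{BH}, and the same steps apply here. The category of $\Gamma$-spaces is a full subcategory of the category of global spaces over $B\Gamma$, and restriction is given by pullback \cite{LNP}. Restriction along a cover has a right adjoint, the indexed product, which commutes with all restrictions. Unfurling \cite{Bar} therefore gives a functor on $\Span$.

Pass to the subfunctor of spaces that are equivalent to closed smooth equivariant manifolds. Indexed products preserve inclusions of summands and their pullbacks. Hence the functor extends to manifolds with a disjoint basepoint, and then to the sifted cocompletions of these categories. Inverting the maps that are equivalences on all fixed point spaces gives pointed $\Gamma$-spaces. Restrictions and norms preserve these maps, because each fixed point space of the output is a smash product of fixed point spaces of the input. Indeed, this holds for manifolds, and both sides preserve sifted colimits.

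Finally, $\Sp^{B\Gamma}$ is obtained by inverting the representation spheres \cite[Appendix C]{GM}. This inversion is also universal among symmetric monoidal functors that preserve only sifted colimits \cite[Lemma 4.1]{BH}. Since norms and restrictions preserve representation spheres, the functor passes to spectra.
\end{proof}

We write $\Sp^\Gamma$ for $\Sp^{B\Gamma}$. On the categories $\CAlg(\Sp^X)$, both restrictions and norms preserve all colimits.

\begin{definition}
Let $\cI$ be a category over $\cG$. A \emph{ring on $\cI$} is a section over $\cI^{\op}$ of the cocartesian fibration classified by $X\mapsto\CAlg(\Sp^X)$. It consists of rings $M_X$ and coherent maps $\alpha^*M_Y\to M_X$ for $\alpha\colon X\to Y$. It is \emph{global} if these maps are equivalences for injective $\alpha$. A \emph{normed structure} on a ring on $\cG$ is an extension of the section from $\cG^{\op}$ to $\Span$.
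\end{definition}

We write $\Map_{\cI}$ for the mapping spaces of rings on $\cI$, and $M^\Gamma$ for the $\Gamma$-fixed points of $M_{B\Gamma}=M_\Gamma$. Limits and colimits of rings on $\cI$ are computed pointwise. Restriction along $u\colon\cI\to\cI'$ has left and right adjoints, the relative Kan extensions \cite[Section 4.3]{HTT}
\[
(u_!M)_X=\colim_{\alpha\colon X\to uY}\alpha^*M_Y,\qquad
(u_*M)_X=\lim_{\alpha\colon uY\to X}\alpha_*M_Y.
\]

We use two standard facts about modules. Let $F\colon\cB\to\cD$ be a map of diagrams of tensor categories, and let $W(F)$ be the family of rings in $\cB$ obtained by applying the right adjoints of $F$ to the units. For a compatible family of rings $M$ in $\cB$, \cite[Corollary 4.8.5.21]{HA} gives
\begin{equation}\label{modules}
\Map(M,W(F))\simeq\Map(F(M),1)\simeq\Map_{\cB/}(\Mod(M),\cD).
\end{equation}
For a single functor $F$, suppose that $\cB$ is generated by dualizable objects, that the unit of $\cD$ is compact, and that the image of $F$ generates $\cD$. Then \cite[Proposition 5.29]{MNN} gives
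\begin{equation}\label{monadic}
\Mod(W(F))\simeq\cD.
\end{equation}

\section{A criterion for norms}\label{criterion}

The aim of this section is to reduce the construction of a normed structure to the contractibility of certain mapping spaces.

\begin{lemma}\label{monad}
Let $\PP$ be a monad and let $x$ be an object such that $\Map(\PP^nx,x)$ is contractible for all $n\geq0$. Then the space of $\PP$-algebra structures on $x$ is contractible.
\end{lemma}

\begin{proof}
The monad restricts to the full subcategory on the objects $\PP^nx$, in which $x$ is terminal. The forgetful functor from algebras creates limits \cite[Corollary 4.2.3.3]{HA}. Hence $x$ admits an algebra structure, and every such structure is a terminal algebra in this subcategory. The space of terminal algebras and the space of automorphisms of $x$ are both contractible.
\end{proof}

Let $M$ be a ring on $\cG$, let $G$ be a finite abelian group, and let $Z\to BG$ be a cover. Define a ring $N_ZM$ on $\cA_{/BG}$ by letting $(N_ZM)_Y$ be the norm of $M_{Z\times_{BG}Y}$ along the projection to $Y$. This construction takes disjoint unions of covers to coproducts of rings.

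\begin{prop}\label{crit}
Let $M$ be a ring on $\cG$ that is right Kan extended from $\cA$. Assume that $\Map_{\cA_{/BG}}(N_ZM,M)$ is contractible for every finite abelian group $G$ and every cover $Z\to BG$. Then the space of normed structures on $M$ is contractible.
\end{prop}

\begin{proof}
Restriction of sections from $\Span$ to $\cG^{\op}$ is conservative, preserves colimits, and has a left adjoint. It is therefore monadic. Let $\PP$ be the monad.

The ring $(\PP M)_Y$ is a colimit indexed by the spans $X\leftarrow Z\to Y$. The spans whose backward map is an equivalence form a reflective, and hence cofinal, subcategory. This subcategory is the groupoid of covers of $Y$. Let $\Cov_n(Y)$ be the groupoid of towers of covers $Z_n\to\cdots\to Z_0=Y$. Since norms preserve colimits of rings, iteration gives
\[
(\PP^nM)_Y\simeq\colim_{Z_\bullet\in\Cov_n(Y)}N_{Z_n/Y}M_{Z_n},
\]
naturally in $Y$.

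Let $P$ be a presheaf on $\cA$ with a map to $\Cov_n$. Define a ring $M[P]$ on $\cA$ by the same formula, with $P(Y)$ in place of $\Cov_n(Y)$. In other words, $M[P]$ is the left Kan extension of the ring $N_{Z_n/Y}M_{Z_n}$ along $\cA_{/P}\to\cA$. The functor $P\mapsto M[P]$ preserves colimits. If $P$ is represented by $BG$, with $G$ finite, then
\[
\Map_{\cA}(M[P],M)\simeq\Map_{\cA_{/BG}}(N_{Z_n}M,M)\simeq\ast.
\]
Now $\Cov_n(BA)\simeq\Cov_n(B\pi_0A)$, and $\pi_0$ is left adjoint to the inclusion of the finite groups in $\cA$. Thus $\Cov_n$, as a presheaf on $\cA$, is a colimit of presheaves of this form. It follows that
\[
\Map_{\cG}(\PP^nM,M)\simeq\Map_{\cA}(M[\Cov_n],M)\simeq\ast,
\]
and Lemma \ref{monad} applies.
\end{proof}

\section{Equivariant elliptic cohomology}\label{elliptic}

In this section we review the construction of $R$, in a form that makes its uniqueness visible. The construction is due to Lurie \cite{Survey}, Gepner and Meier \cite{GM}, and Gepner, Linskens, and Pol \cite{GLP}.

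An elliptic curve over a ring $S$ is a strict abelian group object in flat spectral schemes over $S$ whose underlying scheme is an elliptic curve. A preorientation of a strict abelian group object $C$ is a map of $\Z$-modules $\Z[2]\to C(S)$. It is an orientation if it identifies the formal completion of $C$ with the Quillen formal group. The stack $\cM$ classifies oriented elliptic curves and carries the Goerss--Hopkins--Miller sheaf on the classical stack $\cM_{\mathrm{ell}}$ \cite[Section 7]{Ell2}. Mathew and Meier \cite[Theorem 7.2]{MM} prove that $\cM_{\mathrm{ell}}$ is affine over the stack of formal groups, and that global sections give an equivalence
\begin{equation}\label{affine}
\QCoh(\cM)\simeq\Mod(\TMF).
\end{equation}

By \eqref{maps}, the category $\cT^{\op}$ is equivalent to the category of $\Z$-modules under $\Z[2]$ of the form $\Z[2]\oplus T^*$. Preoriented abelian group objects $C$ are therefore the same as product-preserving functors $BT\mapsto C_T$ on $\cT$, where $C_T=\Hom(T^*,C)$. For a closed subgroup $A\subseteq T$, we write $C_A=\Hom(A^*,C)$ for the kernel of $C_T\to C_{T/A}$. If $C$ is an elliptic curve, then a surjection $A\to A'$ induces a flat and proper map $C_A\to C_{A'}$.

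\begin{definition}
Let $C$ be an oriented elliptic curve over a ring or over $\cM$. A \emph{realization} for $C$ is a family of tensor functors
\[
F_T\colon\Sp^T\longrightarrow\QCoh(C_T)
\]
that is natural in $BT\in\cT^{\op}$. Naturality for a basepoint $e\colon\ast\to BT$ gives a map of rings
\begin{equation}\label{mate}
F_T(DT_+)=F_T(e_*1)\longrightarrow e_*\cO,
\end{equation}
where $D$ denotes the dual. The realization is \emph{normalized} if \eqref{mate} is an equivalence for $T=S^1$.
\end{definition}

For a normalized realization, \eqref{mate} is an equivalence for every torus. Indeed, both sides are external products of the corresponding objects for the circle.

\begin{prop}\label{realization}
The space of normalized realizations for $C$ is contractible.
\end{prop}

\begin{proof}
Let $\cX$ be the category of pairs $(BT,X)$, where $X$ is a finite $T$-complex. A map in $\cX$ consists of a map $\beta\colon BT'\to BT$ and a map $X'\to\beta^*X$. A realization determines rings $\Ell_T(X)=F_T(DX_+)$ in $\QCoh(C_T)$, which form a section over $\cX^{\op}$. By the universal property of $\Sp^T$, this identifies the space of realizations with the space of those sections for which
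\begin{enumerate}
\item[(a)] the maps $\beta^*\Ell_T(X)\to\Ell_{T'}(\beta^*X)$ are equivalences;
\item[(b)] $\Ell_T$ takes finite colimits to limits and finite products to tensor products;
\item[(c)] the values of $\Ell_T$ are dualizable, and its reduced values on representation spheres are invertible.
\end{enumerate}

Let $\cX_0\subset\cX$ be the full subcategory of orbits. A map from an orbit $(BT',T'/A')$ to $(BT,X)$ factors universally through the $T$-orbit $T/\beta(A')$. Thus the right Kan extension of a section over $\cX_0^{\op}$ has value $\lim_{T/A\to X}\Ell_T(T/A)$ at $(BT,X)$. For a realization, this limit is the dual of $F_T(X_+)$. So every realization is right Kan extended from $\cX_0$, and restriction to $\cX_0$ is a monomorphism on the space of realizations.

An orbit is the same as an injective map $BA\to BT$. By \eqref{maps}, this map has a cofiber $q\colon BT\to B\bar T$ in $\cA$, where $\bar T=T/A$. The cofiber comes with a basepoint $e$, and the orbit is the pullback of the free $\bar T$-orbit. All of this is functorial on $\cX_0$. For a normalized realization, \eqref{mate} now gives an equivalence
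\[
\Ell_T(T/A)\simeq q^*F_{\bar T}(e_*1)\xrightarrow{\ \simeq\ }q^*e_*\cO=\cO_{C_A}
\]
that is natural in the orbit and in $F$. The target does not involve $F$. Hence the monomorphism above is null-homotopic on the space of normalized realizations, and that space is empty or contractible.

For existence, let $\Ell$ be the right Kan extension of $T/A\mapsto q^*e_*\cO$. It takes finite colimits to limits. It also takes products of a $T$-complex and a $T'$-complex to external tensor products, as one checks on orbits. Condition (a) holds for surjective $\beta$, since these preserve orbits and their quotient tori. Every orbit is pulled back from a free orbit along a surjection, and every homomorphism of tori is a surjection followed by the inclusion of a direct factor. So (a) reduces to the case of $\ast\to BS^1$ and the free orbit. Locally on the base, the orientation identifies the map in question with the Eilenberg--Moore equivalence $S\otimes_{S^{BS^1}}S\simeq S^{S^1}$; compare \cite[Section 8]{GM}.

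Condition (b) follows by applying (a) to the diagonal of $T$. The reduced value on the sphere of the standard character of $S^1$ is the fiber $\cO(-e)$ of $\cO\to e_*\cO$, which is invertible. With (a) and (b), this gives (c). The resulting realization is normalized by construction.
\end{proof}

\begin{definition}
Let $L$ be the normalized realization for $\cC$. Define $R$ on $\cT$ to be $W(L)$. Extend it to $\cA$ by left Kan extension, and then to $\cG$ by right Kan extension.
\end{definition}

\begin{prop}\label{basic}
The ring $R$ is global. Its fixed points are $R^A=\cO(\cC_A)$ for $A$ abelian, and $R^\Gamma=\lim_{BA\to B\Gamma}R^A$ in general. The realization $L$ induces natural equivalences $\Mod(R_T)\simeq\QCoh(\cC_T)$.
\end{prop}

\begin{proof}
For $A\subseteq T$, the $A$-fixed points of $R_T$ are the global sections of $\Ell_T(T/A)$, that is, $\cO(\cC_A)$. This identification is natural in the pair $A\subseteq T$. Hence a map of tori under $A$, both containing $A$, induces an equivalence between the restrictions to $A$.

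The injective maps are cofinal in the colimit $R_A=\colim_{\alpha\colon BA\to BT}\alpha^*R_T$. To see this, fix one embedding $A\subseteq T_0$. The natural zigzag $T'\leftarrow T'\times T_0\to T\times T_0$ contracts the category of factorizations of a given $A\to T$ through an embedding $A\subseteq T'$. Taking $T$ trivial shows that the category of embeddings is weakly contractible as well. Thus $R_A$ is the restriction of $R_T$ for any embedding $A\subseteq T$, and $R$ is global on $\cA$.

Let $R(-)$ be the extension of $BA\mapsto R^A$ to presheaves on $\cA$ that takes colimits to limits. For $\Gamma'\subseteq\Gamma$, the $\Gamma'$-fixed points of $R_\Gamma$ are
\[
\lim_{BA\to B\Gamma}R(BA\times_{B\Gamma}B\Gamma')\simeq R(B\Gamma'),
\]
because colimits of presheaves are universal. So $R$ is global on $\cG$.

The unit of $\QCoh(\cC_T)$ is compact by \eqref{affine}. The image of $L_T$ contains all powers of an external product of copies of $\cO(e)$, which is relatively ample. These powers generate $\QCoh(\cC_T)$, again using \eqref{affine}. Now apply \eqref{monadic}.
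\end{proof}

\section{The universal property}\label{universal}

We show that $R$ maps uniquely to the theory attached to any oriented elliptic curve over a suitable base. Call a ring $S$ \emph{regular} if it is even and weakly periodic and $\pi_0S$ is a regular Noetherian ring. We begin with two reconstruction lemmas. The first is known in greater generality \cite{BDL}.

\begin{lemma}\label{points}
For a regular ring $S$, the map $\cM(S)\to\Map(\TMF,S)$ is an equivalence.
\end{lemma}

\begin{proof}
By Landweber exactness, the classical stack underlying $\cM\times\Spec S$ is the fiber product of $\cM_{\mathrm{ell}}$ and $\Spec\pi_0S$ over the stack of formal groups. This is an affine scheme, so $\cM\times\Spec S$ is affine. Its ring of functions is $\TMF\otimes S$ by \eqref{affine}. Both sides are therefore the space of sections of $\Spec(\TMF\otimes S)\to\Spec S$.
\end{proof}

\begin{lemma}\label{tannaka}
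Let $C$ be an elliptic curve over a regular ring $S$, and let $Y$ be a spectral scheme over $S$ that is locally the spectrum of a regular ring. Then pullback identifies $\Map_S(Y,C_T)$ with the space of $S$-linear tensor functors $\QCoh(C_T)\to\QCoh(Y)$.
\end{lemma}

\begin{proof}
Choose a line bundle $\Lambda$ on $C_T$ and sections $s_1,\dots,s_r$ whose nonvanishing loci $U_i$ are affine and cover $C_T$. For example, one can take an external product of copies of $\cO(3e)$. Both spaces in the statement are Zariski sheaves on $Y$. Each has a subsheaf on which $s_i$ becomes invertible. The comparison map is an equivalence on these subsheaves and on their intersections, since for an affine open $U$ both sides classify $S$-algebra maps out of $\cO(U)$. These subsheaves cover $\Map_S(-,C_T)$, so it remains to check that they cover the sheaf of tensor functors.

Let $F$ be a tensor functor, and localize at a point of $Y$, with local ring $B$. An invertible module over a regular local ring $B$ is a shift of $B$ \cite{BR}. So the $F(s_i)$ are homogeneous elements of $\pi_*B$. The tensor product of the cofibers of the $s_i$ is zero, and hence so is the tensor product of the cofibers of the $F(s_i)$. By Nakayama's lemma, some $F(s_i)$ is a unit. It remains a unit in a neighborhood of the point.
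\end{proof}

\begin{prop}\label{initial}
Let $C'$ be an oriented elliptic curve over a regular ring $S$, and let $F$ be a normalized realization for $C'$. Then $\Map_{\cT}(R,W(F))$ is contractible. Its unique point induces the map $\TMF\to S$ that classifies $C'$, and the pullback functors $\QCoh(\cC_T)\to\QCoh(C'_T)$.
\end{prop}

\begin{proof}
By \eqref{modules} and Proposition \ref{basic}, the space in question is the fiber over $F$ of the map
\begin{equation}\label{restrict}
\Map(\QCoh(\cC_\bullet),\QCoh(C'_\bullet))\longrightarrow\Map(\Sp^\bullet,\QCoh(C'_\bullet)).
\end{equation}
Here the mapping spaces are formed in diagrams of tensor categories on $\cT^{\op}$.

Evaluation at the trivial torus maps the source of \eqref{restrict} to $\Map(\TMF,S)$. By Lemma \ref{points}, this is the space of oriented elliptic curves $C''$ over $S$. The fiber over $C''$ is the space of $S$-linear maps $\QCoh(C''_\bullet)\to\QCoh(C'_\bullet)$. By Lemma \ref{tannaka}, it is the space of natural transformations $C'_\bullet\to C''_\bullet$. So the source of \eqref{restrict} is the space of pairs $(C'',\phi)$, where $\phi\colon C'\to C''$ is a homomorphism that preserves the orientations.

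The realization attached to $(C'',\phi)$ is normalized if and only if $\phi^*e_*\cO\to e_*\cO$ is an equivalence. This condition forces the kernel of $\phi$ on the underlying elliptic curves to be trivial. By flatness, it holds exactly when $\phi$ is an equivalence.

By Proposition \ref{realization}, the normalized realizations form a single contractible component of the target of \eqref{restrict}. The fiber over $F$ is therefore the space of pairs $(C'',\phi)$ with $\phi$ an equivalence. This space is contractible.
\end{proof}

\section{Isogenies}\label{isog}

This section treats norm maps on the open stratum, where isogenies enter. Fix a finite abelian group $G$, a regular ring $S$, and a map $\Spec S\to\Inj(G^*,\cC)$. This gives an oriented elliptic curve $C$ over $S$ and a fiberwise injective homomorphism $l\colon G^*\to C$. For $\chi\colon G\to T$, we write $l(\chi)\in C_T(S)$ for the point $l\circ\chi^*$.

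Define a ring on $\cA_{/BG}$ by
\[
\underline S=R\otimes_{R^G}S.
\]
If $A\to G$ has image a proper subgroup $K$, then $\underline S_A=0$. Indeed, $R_A$ is an $R^K$-algebra and $\cC_K$ is disjoint from $\Inj(G^*,\cC)$. Let $\cJ\subset\cA_{/BG}$ be the full subcategory of surjections $A\to G$. Let $\cJ_0\subset\cJ$ consist of those whose kernel is a torus. Every object of $\cJ_0$ is equivalent to one of the form $BT\times BG$. Set
\[
\cD_A=\Mod(\underline S_A).
\]
By Proposition \ref{basic}, each map $BA\to BT$ induces an $S$-linear tensor functor $\QCoh(C_T)\to\cD_A$.

\begin{lemma}\label{local}
The projection $T\times G\to T$ induces an equivalence $\QCoh(C_T)\simeq\cD_{T\times G}$. Under this equivalence, the functor $\QCoh(C_{T'})\to\cD_{T\times G}$ induced by a homomorphism $(\beta,\chi)\colon T\times G\to T'$ is pullback along the map $x\mapsto\beta(x)+l(\chi)$.
\end{lemma}

\begin{proof}
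Let $A=T\times G$, and choose an embedding of $G$ in a torus $T''$. The category $\cD_A$ is generated by the objects $\underline S_A\otimes A/A'_+$ for which $A'$ surjects onto $G$, as the others vanish. For such $A'$, the group $A/A'$ is a quotient of $T$. It is thus a product of circles on which $A$ acts through characters, and these characters extend to $T\times T''$. So the image of the restriction functor
\[
\QCoh(\cC_{T\times T''})\simeq\Mod(R_{T\times T''})\longrightarrow\cD_A
\]
generates $\cD_A$.

The right adjoint of this functor sends the unit to $\cO_{\cC_A}\otimes_{R^G}S$. This is the pushforward of the structure sheaf along the affine map
\[
C_T=\cC_T\times_{\cM}\Spec S\longrightarrow\cC_T\times_{\cM}\cC_G\longrightarrow\cC_{T\times T''}.
\]
The first claim follows from \eqref{monadic}. For the second, extend $\chi$ to $T''$ and use naturality for the resulting map of tori $T\times T''\to T'$.
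\end{proof}

Now fix a subgroup $H\subseteq G$. For $BA\in\cJ$, let $A_H\subseteq A$ be the preimage of $H$. Then $BA_H=BA\times_{BG}BH$, and we obtain a functor $u\colon\cJ\to\cA$ with $u(BA)=BA_H$. Consider the functors
\[
\nu_A\colon\Sp^{A_H}\longrightarrow\cD_A,\qquad X\longmapsto\underline S_A\otimes N_{A_H}^AX,
\]
which are natural in $BA\in\cJ$. They are symmetric monoidal and preserve sifted colimits and the zero object. The cross terms in the norm of a sum are induced from proper subgroups of $A$ that contain $A_H$. Such subgroups do not surject onto $G$, so the cross terms vanish in $\cD_A$. Therefore $\nu_A$ is a tensor functor.

Let $u_*\cD$ be the right Kan extension of the diagram of tensor categories $\cD$ along $u$. By adjunction, $\nu$ gives a map $F\colon\Sp^\bullet\to u_*\cD$ of diagrams on $\cA^{\op}$.

\begin{lemma}\label{quotient}
There is an oriented elliptic curve $C'$ over $S$, with underlying curve $C/l((G/H)^*)$, such that $(u_*\cD)_T\simeq\QCoh(C'_T)$ naturally in $BT\in\cT$. The restriction of $F$ to $\cT$ is a normalized realization for $C'$.
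\end{lemma}

\begin{proof}
The category $(u_*\cD)_T$ is the limit of the $\cD_A$ over the pairs consisting of an object $BA\in\cJ$ and a map $BA_H\to BT$. Let $t$ be the pair given by $BT\times BG$ and the projection $BT\times BH\to BT$. The space of maps from an arbitrary pair to $t$ is a fiber of
\[
\Map(BA,BT)\longrightarrow\Map(BA_H,BT).
\]
Since $T$ is divisible and $A/A_H\cong G/H$, formula \eqref{maps} shows that this fiber is a torsor under the finite group $\Pi=\Hom(G/H,T)$. Hence the full subcategory on $t$ is $B\Pi$. It is cofinal, both among all pairs and among the pairs with $BA\in\cJ_0$.

By Lemmas \ref{tannaka} and \ref{local}, the restriction of $\cD$ to $\cJ_0$ has the form $\QCoh(Y_A)$ for a functor $Y$ from $\cJ_0$ to spectral schemes over $S$. Let $C'_T$ be the colimit of the $Y_A$, formed in \'etale sheaves, over the pairs with $BA\in\cJ_0$. This is functorial in $BT$, and we have
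\[
\QCoh(C'_T)\simeq(u_*\cD)_T,\qquad C'_T\simeq C_T/\Pi.
\]

An element $\chi\in\Pi$ acts on $T\times G$ by $(z,g)\mapsto(z\chi(g),g)$. By Lemma \ref{local}, it acts on $C_T$ as translation by $l(\chi)$. The action is free because $l$ is fiberwise injective. So $C_T\to C'_T$ is a finite \'etale cover of flat spectral schemes, and the scheme underlying $C'_T$ is $\Hom(T^*,C/l((G/H)^*))$.

These covers are natural in $BT$, since $t$ is. In particular, $BT\mapsto C'_T$ preserves finite products, as this can be checked on underlying schemes. Thus $C'=C'_{S^1}$ is a preoriented elliptic curve, and $C\to C'$ is an \'etale homomorphism that preserves preorientations. It induces an equivalence of formal completions, so $C'$ is oriented.

It remains to check the normalization. Let $\lambda$ be the standard character of $S^1$. Then $DS^1_+$ is the cofiber of the Euler class $S^{-\lambda}\to S^0$. The norm of this map from $S^1\times H$ to $S^1\times G$ is the Euler class of the induced representation
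\[
\bigoplus_{\chi\in(G/H)^*}\lambda\otimes\chi.
\]
By Lemma \ref{local}, its image in $\QCoh(C)$ is the inclusion of the ideal sheaf of the divisor $\sum_\chi[-l(\chi)]$. This divisor is the kernel of $C\to C'$. By \'etale descent, the homotopy sheaves of $F_{S^1}(DS^1_+)$ are the quotients of those of $\cO_{C'}$ by the ideal of the zero section. The map \eqref{mate} is a map under $\cO_{C'}$, so it is an equivalence.
\end{proof}

\begin{prop}\label{stratum}
For every cover $Z\to BG$, the space $\Map_{\cA_{/BG}}(N_ZR,\underline S)$ is contractible.
\end{prop}

\begin{proof}
Since $N_ZR$ is a coproduct over the components of $Z$, we may assume that $Z=BH$. The ring $\underline S$ vanishes outside $\cJ$, and no object of $\cJ$ maps to an object outside $\cJ$. So $\underline S$ is right Kan extended from $\cJ$. Using \eqref{modules} twice, we find
\begin{align*}
\Map_{\cA_{/BG}}(N_ZR,\underline S)&\simeq\Map_{\cJ}(N_ZR,\underline S)\\
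&\simeq\Map_{u^*\Sp^\bullet/}(u^*\Mod(R),\cD)\\
&\simeq\Map_{\Sp^\bullet/}(\Mod(R),u_*\cD)\\
&\simeq\Map_{\cA}(R,W(F)).
\end{align*}
On $\cA$, the ring $R$ is left Kan extended from $\cT$. The last space is therefore $\Map_{\cT}(R,W(F))$, which is contractible by Lemma \ref{quotient} and Proposition \ref{initial}.
\end{proof}

\section{The normed structure}\label{glue}

We now assemble the strata and prove Theorem \ref{main}. Let $G$ be a finite abelian group and let $Q$ be an $R_G$-algebra in $\Sp^G$. Define a global ring $R\otimes Q$ on $\cA_{/BG}$ whose value at $\alpha\colon BA\to BG$ is
\[
(R\otimes Q)_A=R_A\otimes_{\alpha^*R_G}\alpha^*Q.
\]

\begin{lemma}\label{limits}
The functor $Q\mapsto R\otimes Q$ preserves limits.
\end{lemma}

\begin{proof}
As these rings are global, it suffices to consider the $A$-fixed points of $(R\otimes Q)_A$ for each $\alpha$. Let $K$ be the image of $A$ in $G$, and let $\sigma\colon A\to K$ be the induced surjection. For $K'\subseteq K$ we have $\cC_{\sigma^{-1}K'}\simeq\cC_A\times_{\cC_K}\cC_{K'}$. The stack $\cC_K$ is finite over $\cM$, so $\QCoh(\cC_K)\simeq\Mod(R^K)$. Base change then gives $R^{\sigma^{-1}K'}\simeq R^A\otimes_{R^K}R^{K'}$. In other words, $\sigma_*R_A\simeq R^A\otimes_{R^K}R_K$.

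The projection formula for $\sigma_*$ now yields
\[
(R\otimes Q)^A\simeq R^A\otimes_{R^K}Q^K.
\]
The $R^K$-module $R^A$ is dualizable because $\cC_A\to\cC_K$ is flat and proper. So the right side preserves limits in $Q$.
\end{proof}

Let $\cP$ be the family of proper subgroups of $G$. Fix an \'etale map $\Spec S_0\to\cM$, and set
\[
Q=R_G\otimes_{\TMF}S_0,\qquad\widehat Q=F(E\cP_+,Q).
\]

\begin{lemma}\label{regular}
Let $Q'$ be $Q$ or $\widehat Q$, and let $S=\Phi^GQ'$. Then $S$ is regular, the structure map $R^G\to S$ comes from a map $\Spec S\to\Inj(G^*,\cC)$, and $\widetilde E\cP\otimes Q'\simeq R_G\otimes_{R^G}S$. Moreover, $\Phi^GR\simeq\cO(\Inj(G^*,\cC))$.
\end{lemma}

\begin{proof}
Let $V$ be the sum of the nontrivial characters of $G$, so that $E\cP=S(\infty V)$ and $\widetilde E\cP=S^{\infty V}$. The representation $V$ is restricted from a torus. By Proposition \ref{basic}, $(R_G\otimes S^{nV})^G$ is the module of sections of the $n$th power of a line bundle on $\cC_G$. The Euler class of $V$ is a section $a$ of this line bundle, whose nonvanishing locus is $\Inj(G^*,\cC)$. This proves the last claim.

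The ring $B=Q^G$ is finite and flat over $S_0$. The same description gives
\[
\Phi^GQ\simeq B[a^{-1}],\qquad\Phi^G\widehat Q\simeq B^{\wedge}_a[a^{-1}].
\]
Since $\pi_0B$ is Noetherian, both rings are flat over $B$. They are therefore even, weakly periodic, and Noetherian, and they define points of $\Inj(G^*,\cC)$.

The classical stack underlying $\Inj(G^*,\cC)$ is regular. In characteristic zero it is \'etale over $\cM_{\mathrm{ell}}$. If it has a point of characteristic $p$, then the $p$-part of $G$ is cyclic, say of order $p^k$. Near such a point it is \'etale over the stack of $\Gamma_1(p^k)$-structures, which is regular \cite[Theorem 5.1.1]{KM}. So $B[a^{-1}]$ is regular. The ring $\pi_0B$ is excellent, so the map to its completion is a regular homomorphism. Hence $B^\wedge_a[a^{-1}]$ is regular as well.

Finally, the map $R_G\otimes_{R^G}S\to\widetilde E\cP\otimes Q'$ is an equivalence on $G$-fixed points, and both sides vanish on proper subgroups.
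\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call an $R_G$-algebra $Q'$ \emph{good} if $\Map_{\cA_{/BG}}(N_ZR,R\otimes Q')$ is contractible for every cover $Z\to BG$. By Proposition \ref{crit}, it suffices to show that $R_G$ is good for every finite abelian group $G$. By Lemma \ref{limits}, a limit of good algebras is good. By \eqref{affine} and \'etale descent, $R_G$ is a limit of algebras of the form $Q=R_G\otimes_{\TMF}S_0$. We show that these are good by induction on the order of $G$.

Let $K$ be a proper subgroup, and let $i\colon\cA_{/BK}\to\cA_{/BG}$ be the induced functor. The value of the right Kan extension $i_*M$ at $BA$ is the product of the coinductions of the values of $M$ on the components of $BA\times_{BG}BK$. Since $R\otimes Q$ is global, it follows that
\[
R\otimes F(G/K_+,Q)\simeq i_*i^*(R\otimes Q).
\]
Thus
\[
\Map_{\cA_{/BG}}(N_ZR,R\otimes F(G/K_+,Q))\simeq\Map_{\cA_{/BK}}(N_{Z\times_{BG}BK}R,\ R\otimes(R_K\otimes_{\TMF}S_0)).
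\]
This space is contractible by induction, so $F(G/K_+,Q)$ is good. The algebra $\widehat Q$ is the limit of the algebras $F(G/K_+,Q)$ over the orbits with proper isotropy. Hence $\widehat Q$ is good. If $G$ is trivial, then $\widehat Q=0$, which is also good.

By Lemma \ref{regular} and Proposition \ref{stratum}, the algebras $\widetilde E\cP\otimes Q$ and $\widetilde E\cP\otimes\widehat Q$ are good. The isotropy separation square expresses $Q$ as the pullback
\[
Q\simeq\widehat Q\times_{\widetilde E\cP\otimes\widehat Q}(\widetilde E\cP\otimes Q).
\]
So $Q$ is good.
\end{proof}

\section{The relation to level structures}

In this last section we identify the resulting power operations and connect them with the rings computed in \cite{HS}.

\begin{proof}[Proof of Theorem \ref{hecke}]
Since $\Phi^GN_H^G\simeq\Phi^H$, the norm gives a ring map $\Phi^HR\to\Phi^GR$. Let $\Spec S\to\Inj(G^*,\cC)$ be \'etale, corresponding to a pair $(C,l)$. The stack $\Inj(H^*,\cC)$ is affine over $\cM$. By Lemma \ref{points}, the composite $\Phi^HR\to\Phi^GR\to S$ is therefore an $S$-point of $\Inj(H^*,\cC)$. These points are natural in $S$ and define the map of stacks.

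The normed structure gives a map $N_{BH}R\to R\to\underline S$ of rings on $\cA_{/BG}$. This must be the unique map of Proposition \ref{stratum}. By Proposition \ref{initial}, the elliptic curve underlying our $S$-point is the curve $C'$ of Lemma \ref{quotient}, and the induced functor $\QCoh(\cC)\to(u_*\cD)_{S^1}$ is pullback to $C'$.

Let $\chi\in H^*$. The point of $C'$ assigned to $\chi$ corresponds to the tensor functor
\[
\QCoh(\cC)\longrightarrow\Mod(R_H)\longrightarrow\cD_G=\Mod(S).
\]
This is the component of the previous functor at the pair $(BG,\chi)$. An extension $\tilde\chi\in G^*$ of $\chi$ defines a map from this pair to the pair $t$ in the proof of Lemma \ref{quotient}. By Lemma \ref{local}, the point is the image of $l(\tilde\chi)$ in $C'$, which is $\bar l(\chi)$.
\end{proof}

For $X\in\cG$, let $R^0(X)$ be the set of homotopy classes of maps from the unit to $R_X$. A cover $f\colon X\to Y$ now has a multiplicative transfer $N_f\colon R^0(X)\to R^0(Y)$. As usual, the total power operation
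\[
P_m\colon R^0(B\Gamma)\longrightarrow R^0(B(\Gamma\wr\Sigma_m))
\]
is obtained from the span $B\Gamma\leftarrow B(\Gamma\times(\Gamma\wr\Sigma_{m-1}))\to B(\Gamma\wr\Sigma_m)$.

Let $x\in R^0(X)$, and let $\alpha\colon BA\to X$ be a map with $A$ finite abelian. Then $\alpha^*x$ defines a function on the classical stack underlying $\cC_A$. We write $x(\alpha,C,l)$ for its value on an ordinary elliptic curve $C$ with a homomorphism $l\colon A^*\to C$. The next formula is the integral counterpart of the character formulas in \cite{Gan09,BS,BBS}.

\begin{cor}\label{formula}
Let $f\colon X\to Y$ be a cover and let $\alpha\colon BA\to Y$ be a map with $A$ finite abelian. Write $BA\times_YX=\coprod_iBA_i$, with maps $\alpha_i\colon BA_i\to X$. If $l\colon A^*\to C$ is fiberwise injective, then
\[
(N_fx)(\alpha,C,l)=\prod_ix\bigl(\alpha_i,\ C/l((A/A_i)^*),\ \bar l_i\bigr),
\]
where $\bar l_i$ is the homomorphism induced by $l$ on $A_i^*$.
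\end{cor}

\begin{proof}
Norms commute with restriction, so $\alpha^*N_fx=\prod_iN_{A_i}^A(\alpha_i^*x)$. The image of each factor in $\pi_0\Phi^AR$ is computed by Theorem \ref{hecke}.
\end{proof}

\begin{example}
Let $x\in\pi_0\TMF$ have underlying modular function $j$. Its norm to $\Z/p$ defines a function on the $p$-torsion of the universal elliptic curve. This function is $j(C)^p$ on the zero section and $j(C/\langle P\rangle)$ at a point $P\neq0$. That these values fit together integrally is a form of Kronecker's congruence.
\end{example}

Finally, let $E$ be a Morava $E$-theory of height $n\in\{1,2\}$ over $\overline{\mathbb F}_p$, and let $h=2-n$. Choose an elliptic curve $C$ over $E^0$ and an isomorphism
\[
C[p^\infty]\cong\G\oplus\mathbb T',\qquad\mathbb T'=(\Q_p/\Z_p)^h.
\]
For $n=2$ one can take the universal deformation of a supersingular curve, and for $n=1$ the canonical lift of an ordinary curve. Let $A$ be a finite abelian $p$-group. Huan and Stapleton identify $E^0(\cL^hBA)$ with the ring of functions on $\Hom(A^*,\G\oplus\mathbb T')$. They also identify the torsion-free part of its quotient by the transfer ideal $I_A$ with the ring of functions on $\Level(A^*,\G\oplus\mathbb T')$ \cite[Section 5]{HS}. Evaluation at $C$ therefore gives a ring map $R^0(BA)\to E^0(\cL^hBA)$.

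\begin{cor}
The composite
\[
\pi_0\TMF\xrightarrow{N_e^A}R^0(BA)\longrightarrow(E^0(\cL^hBA)/I_A)^{\mathrm{free}}\cong\cO_{\Level(A^*,\G\oplus\mathbb T')}
\]
is the ring homomorphism that sends $x$ to the function $l\mapsto x(C/\im l)$.
\end{cor}

\begin{proof}
The target is torsion-free, so the two functions may be compared after inverting $p$. The universal level structure is then fiberwise injective, and Corollary \ref{formula} applies.
\end{proof}

\end{document}
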